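\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Vcal}{\mathcal{V}}
\DeclareMathOperator{\Av}{Av}

\title{On finite orbit loci of algebraic dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which subsets of $\CC^k$ are images of the set of finite orbits of a finitely generated algebraic dynamical system over $\Q$. They are exactly the recursively enumerable unions of constructible sets. Each of them is the set of parameters at which a family of translates of one quadratic polynomial automorphism has a periodic point. For example, some such family has a periodic point precisely when its parameter is an algebraic number.
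\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}
\subsection{\unskip}
Whang proved that, in characteristic zero, one can decide whether a finitely generated category of irreducible varieties is finite \cite{whang2}, and whether a given algebraic point has finite orbit under a finitely generated group of automorphisms \cite{whang1}. A motivating example is the mapping class group acting on a moduli space of local systems, where finite orbits correspond to algebraic isomonodromic deformations. There one wants to describe \emph{all} the finite orbits, as Lisovyy--Tykhyy \cite{lt} did for the sixth Painlev\'e equation. In this paper we determine, up to projection, what the set of all finite orbits of an algebraic dynamical system can be.

Call a subset of $\CC^k$ \emph{listable} if it is the union of a recursively enumerable family of constructible sets defined over $\Q$. By a \emph{quadratic automorphism} of $\A^d$ we mean a polynomial automorphism $f$ such that $f$ and $f^{-1}$ have integer coefficients and degree at most $2$. For $k\leq d$ and $c\in\CC^k$, put
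$$f_c(x)=f(x)+(c_1,\dots,c_k,0,\dots,0).$$

\begin{theorem}\label{main}
Let $k\geq1$ and $E\subseteq\CC^k$. The following are equivalent.
\begin{enumerate}
\item[(a)] $E$ is listable.
\item[(b)] There are a variety $V$, a finitely generated monoid $M$ of endomorphisms of $V$, and a morphism $\pi:V\to\A^k$, all defined over $\Q$, such that
$$E=\{\pi(x):x\in V(\CC),\ M\cdot x\text{ is finite}\}.$$
\item[(c)] There is a quadratic automorphism $f$ of some $\A^d$ such that
$$E=\{c\in\CC^k: f_c\text{ has a periodic point in }\CC^d\}.$$
\end{enumerate}
In \textup{(c)}, one may take $d$ to depend only on $k$, compute $f$ from a program listing $E$, and arrange that the degrees of the iterates of $f_c$ grow at most polynomially.
\end{theorem}

The content of the theorem is that (a) implies (c). The evident recursion-theoretic restriction on a finite orbit locus is thus the only one, already for a single automorphism of dynamical degree one.

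Theorem \ref{main} is an analogue over $\CC$ of the Davis--Putnam--Robinson--Matiyasevich (DPRM) theorem, with periodic points in place of integer solutions. It cannot be obtained just by encoding Diophantine equations. A set defined by polynomial equations with integer and complex witnesses is a union of fibers of one constructible set over integer points. If it consists of algebraic numbers, their degrees are therefore bounded. Finite orbit loci obey no such bound.

\begin{corollary}\label{cor:alg}
A subset of $\bar\Q^k$ has the form \textup{(c)} if and only if it is Galois-stable and recursively enumerable. In particular, there is a quadratic automorphism $f$ such that, for $c\in\CC$, the map $f_c$ has a periodic point if and only if $c$ is algebraic.
\end{corollary}

One may equally prescribe the algebraic integers, the totally real numbers, or the singular moduli. The theorem also gives the exact difficulty of some questions about the totality of finite orbits.

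\begin{corollary}\label{cor:dec}
There is an integer $d$ for which the following hold, the input being a quadratic automorphism $f$ of $\A^d$.
\begin{enumerate}
\item The property that $f_c$ has a periodic point for every $c\in\bar\Q$ is $\Pi^0_2$-complete. With $\CC$ in place of $\bar\Q$, it is $\Sigma^0_1$-complete.
\item It is undecidable whether $f$ has a complex periodic point, and whether it has only finitely many.
\end{enumerate}
\end{corollary}

Hilbert's tenth problem has been applied to algebraic dynamics before. Poonen \cite{poonen} showed that one cannot decide whether some automorphism moves a point into a subvariety. Bell \cite{bell}, following a construction of Lee and Nam, showed that nonemptiness of the return set of a polynomial map and two closed subsets is undecidable. Pogudin--Scanlon--Wibmer \cite{psw} obtained undecidability results for difference equations by simulating piecewise polynomial maps; such case distinctions are not available for an automorphism. Matsuzawa--Sano \cite{ms} found an automorphism of $\A^3$ whose isolated periodic points have unbounded height. A Diophantine description of halting sets of machines over the reals was proposed by Blum--Shub--Smale \cite{bss} and ruled out by Skandalis \cite{skandalis}. We do not settle \cite[Question 1.5]{whang1}, which asks whether finiteness of the orbit of a \emph{given} point under noninvertible maps is decidable; see \cite{gwon,kim} for partial results.

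The proof of Theorem \ref{main} rests on the fact that a periodic orbit can be forced to have prescribed time averages. Quadratic Gauss sums then define the integers. The main step is to evaluate polynomials of unbounded degree at a complex point with a system of bounded dimension. We write every polynomial with nonnegative integer coefficients as a correlation of a bounded number of sequences $\exp(2\pi iP(n))$ with $\deg P\leq8$ (Proposition \ref{corr}). We then exclude unintended periodic orbits by a rigidity property of such sequences (Lemma \ref{rigid}). The last device, recognizing a polynomial by its value at a well-chosen integer point, is in the spirit of the work of Denef \cite{denef} and Demeyer \cite{demeyer} on Diophantine sets of polynomials.

Section \ref{sect:2} sets up a class of recurrences and converts them into quadratic automorphisms. Theorem \ref{main} is proved in Section \ref{sect:3}, and its corollaries in Section \ref{sect:4}.

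\section{Background}\label{sect:2}
\subsection{Notations}
We write $\N=\{0,1,2,\dots\}$ and $\ee(x)=\exp(2\pi ix)$. A \emph{sequence} is a function $\Z\to\CC$, whose argument is always called $n$. If $u$ has period $\Pi$, its average is
$$\Av(u)=\frac1\Pi\sum_{n=0}^{\Pi-1}u(n).$$
If $u$ and $u'$ have coprime periods, then $\Av(uu')=\Av(u)\Av(u')$ by the Chinese remainder theorem. For $u$ nowhere zero, put $\partial u(n)=u(n+1)/u(n)$.

\begin{definition}
A \emph{phase of degree $\leq\delta$} is a periodic, nowhere zero sequence $u$ with $\partial^{\delta+1}u=1$.
\end{definition}

\begin{lemma}\label{phase}
The phases of degree $\leq\delta$ are the sequences $a\,\ee(P(n))$ with $a\in\CC^\times$, $P\in\Q[n]$ and $\deg P\leq\delta$.
\end{lemma}

\begin{proof}
Such sequences are clearly phases. Conversely, a phase satisfies $u(n)=\prod_{i=0}^\delta a_i^{\binom ni}$ with $a_i=\partial^iu(0)$. The quotient of $\CC^\times$ by its torsion is a $\Q$-vector space. The image of $u$ in it is a periodic polynomial function, hence constant. So $a_1,\dots,a_\delta$ are roots of unity.
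\end{proof}

\subsection{Listable sets}
We use effective quantifier elimination for algebraically closed fields, and the following two classical results.

\begin{theorem}[DPRM, see \cite{davis}]\label{dprm}
Every recursively enumerable subset of $\Z^j$ is the projection of the set of integer zeros of a polynomial with integer coefficients.
\end{theorem}

\begin{theorem}[Kronecker, see \cite{ee}]\label{kron}
Every Zariski closed subset of $\CC^k$ defined over $\Q$ is the common zero set of $k+1$ polynomials with integer coefficients.
\end{theorem}

The polynomials in Theorem \ref{kron} can be found by search, since equality of zero sets is decidable. Fix an effective enumeration $(F_\nu)_{\nu\in\N}$ of $\Z[T_1,\dots,T_k]$. It follows that every listable $E\subseteq\CC^k$ has the form
\begin{equation}\label{normal}
E=\bigcup_{(\nu_0,\dots,\nu_{k+1})\in R}\{c:F_{\nu_0}(c)\neq0,\ F_{\nu_1}(c)=\dots=F_{\nu_{k+1}}(c)=0\}
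\end{equation}
with $R\subseteq\N^{k+2}$ recursively enumerable.

\subsection{Towers}
\begin{definition}
A \emph{tower} is a finite list of unknown sequences $x_1,x_2,\dots$, some of them marked as \emph{units}, with recurrences
$$x_i(n+1)=g_i(n)x_i(n)+h_i(n)$$
of the following kind:
\begin{enumerate}
\item $g_i$ is either $1$ or one of the units among $x_1,\dots,x_{i-1}$;
\item $h_i$ is a polynomial with integer coefficients in $x_1,\dots,x_{i-1}$ and the inverses of the units among them;
\item $h_i=0$ if $x_i$ is a unit.
\end{enumerate}
A \emph{solution} is a tuple of \emph{periodic} sequences satisfying the recurrences, in which the units are nowhere zero. An unknown with $g_i=1$ and $h_i=0$ is a \emph{constant}. A set $E\subseteq\CC^k$ is \emph{admissible} if it is the set of values of $(x_1,\dots,x_k)$ on the solutions of a tower in which $x_1,\dots,x_k$ are constants not marked as units.
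\end{definition}

A phase $u$ of degree $\leq\delta$ may be used as an unknown, by listing the units $\partial^\delta u,\dots,\partial u,u$ in this order. Then $u(n+1)=\partial u(n)u(n)$ and its inverse may also appear in later recurrences.

\begin{lemma}\label{closure}
The class of admissible sets is unchanged if the solutions of a tower are further subjected to finitely many conditions of the following types:
\begin{enumerate}
\item $\Av(h)=0$, with $h$ an integer polynomial in the unknowns and the inverses of the units;
\item polynomial equations and inequations over $\Z$ among the constants;
\item membership of a tuple of constants in an admissible set.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), append an unknown $y$ with $y(n+1)=y(n)+h(n)$. For periodic $h$, this recurrence has a periodic solution exactly when $\Av(h)=0$. An equation among constants is a special case of (1), and $a\neq0$ is expressed by $aa'=1$ with a new constant $a'$. For (3), append a tower defining the admissible set and equate its initial constants to the given ones.
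\end{proof}

We use Lemma \ref{closure} without further comment. Constants can be moved to the front of a tower in any order, so projections of admissible sets are admissible. A nonzero constant can be equated to a constant marked as a unit, and so can serve as a multiplier $g_i$.

The next proposition combines Whitehead's lemma with a reduction of degree by extra variables, as in \cite{bcw}.

\begin{proposition}\label{affine}
If $E\subseteq\CC^k$ is admissible, then it has the form in Theorem \ref{main}\textup{(c)}, for an $f$ such that the degrees of the iterates of $f_c$ grow at most polynomially.
\end{proposition}

\begin{proof}
Write $U(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $L(t)=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$, and put
$$W(g,\bar g)=U(g)L(-\bar g)U(g)U(-1)L(1)U(-1).$$
Here $\bar g$ is an independent variable. If $g\bar g=1$, then $W(g,\bar g)=\operatorname{diag}(g,\bar g)$.

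Take a tower defining $E$. Give each $x_i$ a partner $\bar x_i$, set $\bar 1=1$, and replace the inverses of units in the $h_i$ by their partners. Let $\phi_c$ be the polynomial map
\begin{align*}
\binom{x_i}{\bar x_i}&\mapsto W(g_i,\bar g_i)\binom{x_i}{\bar x_i}+\binom{h_i}{0}&&\text{for all }i,\\
y_i&\mapsto y_i-x_i+c_i&&\text{for }i\leq k,\\
y_i&\mapsto y_i+x_i\bar x_i-1&&\text{for }x_i\text{ a unit},
\end{align*}
with $y_1,\dots,y_k$ listed as the first coordinates.

Along a periodic orbit we have $x_i\bar x_i=1$ for every unit $x_i$. Indeed, by induction $g_i\bar g_i=1$, so $x_i\bar x_i$ is constant along the orbit, and the periodicity of $y_i$ forces the value $1$. Hence the $x_i$ solve the tower, and $x_i=c_i$ for $i\leq k$ by the periodicity of $y_i$. Conversely, a solution of the tower with $(x_1,\dots,x_k)=c$ gives a periodic orbit: take $\bar x_i=x_i^{-1}$ for the units, and let all other new coordinates be zero. Thus $\phi_c$ has a periodic point if and only if $c\in E$. Each block of coordinates is transformed by an affine map whose coefficients are polynomials in earlier blocks. By induction on the blocks, the degrees of the iterates grow at most polynomially.

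Call a map \emph{elementary} if it adds to one coordinate an integer multiple of a monomial in the others. Updating first the $y_i$, and then the pairs in decreasing order of $i$, writes $\phi_0$ as a composition of elementary maps. With a new coordinate $t$, the successive substitutions
$$t\mapsto t+\mu,\qquad x\mapsto x+tx',\qquad t\mapsto t-\mu,\qquad x\mapsto x-tx'$$
add $\mu x'$ to $x$ and fix $t$, whenever $\mu$ and $x'$ involve neither $x$ nor $t$. So, after adjoining coordinates on which $\phi_c$ acts trivially, we have $\phi_0=\psi_m\circ\dots\circ\psi_1$ with each $\psi_i$ elementary of degree $\leq2$. On the product of $m$ copies of the space, let
$$f(p_1,\dots,p_m)=(\psi_m(p_m),\psi_1(p_1),\dots,\psi_{m-1}(p_{m-1})).$$
This is a quadratic automorphism, and $f_c^m$ acts on each factor by a conjugate of $\phi_c$. The proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sect:3}

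\subsection{Integers and powers}
Our first lemma is the classical computation of the absolute value of a quadratic Gauss sum.

\begin{lemma}\label{gauss}
Let $u$ be a phase of degree $\leq2$ with $\Av(u)=1$, and let $N$ be the order of the root of unity $\zeta=\partial^2u$. Then $u$ has period $N$, we have $\Av(u^{-1})=1/N$, and
\begin{equation}\label{auto}
\Av\left(\frac{u(n-j)}{u(n)}\right)=\begin{cases}1&\text{if }N\mid j,\\0&\text{otherwise.}\end{cases}
\end{equation}
Every root of unity $\zeta$ arises from such a phase.
\end{lemma}

\begin{proof}
Any phase of degree $\leq2$ has the form $u(n)=u(0)a^n\zeta^{n(n-1)/2}$, so
$$u(n-j)/u(n)=a^{-j}\zeta^{j(j+1)/2}\zeta^{-nj}.$$
This has average zero unless $N\mid j$. For $j=N$ it gives $u(n-N)=\lambda u(n)$ with $\lambda=a^{-N}\zeta^{N(N+1)/2}$. If $\lambda=1$, then \eqref{auto} holds, and averaging it over $j$ gives $\Av(u)\Av(u^{-1})=1/N$. Now $\Av(u)=1$ forces $\lambda=1$, which proves the first assertion. Given $\zeta$, choose a root of unity $a$ with $\lambda=1$. Then $\Av(u)\neq0$, and we rescale $u$.
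\end{proof}

\begin{proposition}\label{basic}
The following sets are admissible:
\begin{enumerate}
\item $\{(\zeta,N):\zeta\text{ is a root of unity of order }N\}$;
\item every recursively enumerable subset of $\Z^j$;
\item $\{(a,N,a^N):a\in\CC^\times,\ N\in\Z_{\geq1},\ a^N\neq1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{gauss}, a pair $(\zeta,N)\in\CC^2$ lies in the first set if and only if there is a phase $u$ of degree $\leq2$ with
$$\partial^2u=\zeta,\qquad\Av(u)=1,\qquad N\Av(u^{-1})=1.$$
This proves (1). Hence the positive integers, and then $\Z$, are admissible, and (2) follows from Theorem \ref{dprm}.

For (3), keep these conditions. Add constants $a\neq0$ and $\gamma$, and an unknown $w$ with
$$w(n)=aw(n-1)+u(n),\qquad(1-\gamma)\Av(w/u)=1.$$
In any solution, $w(n)-a^Nw(n-N)=\sum_{j=0}^{N-1}a^ju(n-j)$. Divide by $u(n)=u(n-N)$ and take averages. By \eqref{auto} we get $(1-a^N)\Av(w/u)=1$, so $\gamma=a^N\neq1$. Conversely, if $\gamma=a^N\neq1$, then $w(n)=(1-a^N)^{-1}\sum_{j=0}^{N-1}a^ju(n-j)$ is a solution.
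\end{proof}

\subsection{Polynomials as correlations}
Fix $k\geq1$. The point of the next proposition is that neither the number of phases nor their degree depends on $F$.

\begin{proposition}\label{corr}
There is an integer $r\geq k$, depending only on $k$, with the following property. Given a nonzero $F\in\N[T_1,\dots,T_k]$, one can compute positive integers $D_1,\dots,D_r$ and polynomials $P_1,\dots,P_r\in\Q[n]$ of degree $\leq8$ such that the phases $z_s=\ee(P_s)$ satisfy
$$F(T)=\sum_{j_1=0}^{D_1-1}\cdots\sum_{j_r=0}^{D_r-1}T_1^{j_1}\cdots T_k^{j_k}\,\Av\Big(\prod_{s=1}^rz_s(n-j_s)\Big).$$
\end{proposition}

\begin{proof}
\emph{Step 1: $F$ counts the zeros of a quartic.}
Write $F=\sum_{i=0}^{I-1}T^{\alpha(i)}$ as a sum of monomials, with repetitions. We code the exponents by G\"odel's $\beta$-function. Let $v$ be a positive multiple of $I!$ exceeding all the exponents. The numbers $1+(i+1)v$ for $0\leq i<I$ are pairwise coprime. So there are $\beta_1,\dots,\beta_k\in\N$ such that $\alpha_s(i)$ is the remainder of $\beta_s$ modulo $1+(i+1)v$. Consider the equations
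$$i+i'=I-1,\qquad \beta_s=x_s'(1+(i+1)v)+x_s,\qquad x_s+x_s''=(i+1)v\qquad(1\leq s\leq k).$$
They involve $l=3k+2$ unknowns, which we list as $x=(x_1,\dots,x_l)$, keeping the names $x_1,\dots,x_k$. There is exactly one solution in $\N^l$ for each $0\leq i<I$, and there are no others. Let $Q\in\Z[x]$ be the sum of the squares of the differences of the two sides, and let $S$ be its zero set in $\N^l$. Then $\deg Q\leq4$ and
\begin{equation}\label{count}
F(T)=\sum_{x\in S}T_1^{x_1}\cdots T_k^{x_k}.
\end{equation}
Choose $A\geq1$ with $S\subseteq B=\{0,\dots,A-1\}^l$.

\emph{Step 2: a grid of shifts.}
Let $\Sigma=\{\sigma\in\N^l:\sigma_1+\dots+\sigma_l\leq8\}$, and let $\epsilon_1,\dots,\epsilon_l\in\Sigma$ be the unit vectors. Every polynomial in $\Q[n,x]$ of total degree $\leq8$ can be written as
\begin{equation}\label{polar}
\sum_{\sigma\in\Sigma}R_\sigma(n-\sigma\cdot x),\qquad R_\sigma\in\Q[n],\quad\deg R_\sigma\leq8.
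\end{equation}
To see this, let $e\leq8$ and expand $(n-\sigma\cdot x)^e=\sum_{|\kappa|\leq e}c_\kappa\sigma^\kappa n^{e-|\kappa|}x^\kappa$, where all $c_\kappa\neq0$. The functions $\sigma\mapsto\sigma^\kappa$ with $|\kappa|\leq8$ are linearly independent on $\Sigma$, by Newton interpolation. Hence the powers $(n-\sigma\cdot x)^e$ span the forms of degree $e$.

Let $J$ be the set of integer tuples $j=(j_\sigma)_{\sigma\in\Sigma}$ with $0\leq j_\sigma<D_\sigma$, where
$$D_0=1,\qquad D_{\epsilon_i}=A,\qquad D_\sigma=8A\quad\text{for all other }\sigma.$$
For $j\in J$ put $x=(j_{\epsilon_1},\dots,j_{\epsilon_l})$. Call $j$ \emph{aligned} if $j_\sigma=\sigma\cdot x$ for all $\sigma$. The aligned tuples correspond bijectively to the points $x\in B$. Choose an injection $t:\Sigma\to\N$, and define integers $\lambda_\sigma$ by the identity of linear forms
$$\Lambda(j)=\sum_\sigma\lambda_\sigma j_\sigma=\sum_\sigma(8A)^{t(\sigma)}\Big(j_\sigma-j_0-\sum_{i=1}^l\sigma_i(j_{\epsilon_i}-j_0)\Big).$$
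Evaluating at $(1,\dots,1)$ gives $\sum_\sigma\lambda_\sigma=0$. For $j\in J$, each bracket equals $j_\sigma-\sigma\cdot x$ and has absolute value less than $8A$. Therefore $\Lambda(j)=0$ if and only if $j$ is aligned.

\emph{Step 3: the phases.}
Let $G(x)=\sum_\sigma\lambda_\sigma(\sigma\cdot x)^2$. Choose integers $K$ and $D_*$ with $0\leq G+K<D_*$ on $B$, and put
$$H(x)=G(x)+K+D_*Q(x).$$
For $x\in B$ we have $H(x)\geq0$, and $H(x)<D_*$ if and only if $x\in S$. Write $(n-H(x))^2$ in the form \eqref{polar}, and let $\Delta$ be a common denominator of the coefficients of the $R_\sigma$. Choose an odd prime $p$ exceeding $D_*$ and $\max_BH$. Then choose a prime $q$ exceeding $2p\Delta$ and $\max_J|\Lambda|$. Our index set is $\Sigma\sqcup\{*\}$, numbered so that $\epsilon_1,\dots,\epsilon_k$ come first; thus $r=|\Sigma|+1$. Define
\begin{align*}
P_\sigma(n)&=\frac{\lambda_\sigma n^2}q-\frac{R_\sigma(n)}p\qquad(\sigma\neq0),\\
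P_0(n)&=\frac{\lambda_0n^2+K-n}q-\frac{R_0(n)}p,\qquad\qquad P_*(n)=\frac nq+\frac{n^2}p.
\end{align*}

Let $j\in J$ and $0\leq y<D_*$. Since $j_0=0$ and $\sum\lambda_\sigma=0$, the sequence $z_*(n-y)\prod_\sigma z_\sigma(n-j_\sigma)$ is the product of
$$\ee\Big(\frac{-2n\Lambda(j)+\sum_\sigma\lambda_\sigma j_\sigma^2+K-y}q\Big)\quad\text{and}\quad\ee\Big(\frac{(n-y)^2-\sum_\sigma R_\sigma(n-j_\sigma)}p\Big).$$
These factors have the coprime periods $q$ and $p\Delta$, so we may average them separately. The first has average zero unless $\Lambda(j)=0$, that is, unless $j$ is aligned. For aligned $j$, the two factors are
$$\ee\Big(\frac{G(x)+K-y}q\Big)\quad\text{and}\quad\ee\Big(\frac{(H(x)-y)(2n-y-H(x))}p\Big).$$
As $y$ and $H(x)$ lie in $[0,p)$, the second has average zero unless $y=H(x)$. In that case $H(x)<D_*$, so $x\in S$ and $y=G(x)+K$, and both factors equal $1$.

Thus the average of the product is $1$ if $j$ is aligned, $x\in S$ and $y=H(x)$, and it is $0$ otherwise. The proposition now follows from \eqref{count}.
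\end{proof}

\subsection{Rigidity of phases}
A tower cannot prescribe the initial values of its sequences, so we must control the phases through their averages. For $m\geq1$, let $\Rcal_m$ be the set of phases $u$ of degree $\leq8$ such that
$$\Av(u)=\eta/m\qquad\text{and}\qquad\Av(u^{-1})=\eta^{-1}/m$$
for some root of unity $\eta$ of order at most $m$. By Proposition \ref{basic}, the condition $u\in\Rcal_m$ can be imposed in a tower in which $m$ is one of the constants.

\begin{lemma}\label{rigid}
Let $m\geq1$.
\begin{enumerate}
\item The set $\Rcal_m$ is finite and computable from $m$, and its members take values in a cyclotomic field.
\item Every phase $z$ of degree $\leq8$ with period $m$ and $z(0)^m=1$ is a quotient of two members of $\Rcal_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $u\in\Rcal_m$ have period $\Pi$. The ratios $u(n)/u(n')$ are roots of unity by Lemma \ref{phase}, and
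$$\frac1{\Pi^2}\sum_{0\leq n,n'<\Pi}\frac{u(n)}{u(n')}=\frac1{m^2}.$$
Let $\tau:\bar\Q\to\Q$ be the $\Q$-linear map sending a number to the mean of its conjugates. On a root of unity of order $N$ it takes the value $\mu(N)/\varphi(N)\leq1$. Applying $\tau$, we find $n'$ such that $\tau(u(n)/u(n'))$ has average at least $1/m^2$. Hence the periodic set
$$Y=\{n:\tau(u(n)/u(n'))\geq1/(2m^2)\}$$
has density at least $1/(2m^2)$. So some $18m^2$ consecutive integers include nine elements $n_0,\dots,n_8$ of $Y$. For $n\in Y$, the order $N$ of $u(n)/u(n')$ satisfies $\sqrt{N/2}\leq\varphi(N)\leq2m^2$, so $N\leq8m^4$.

Write $u(n)/u(n')=\ee(P(n))$ with $P\in\Q[n]$ of degree $\leq8$. Then $(8m^4)!\,P(n_i)\in\Z$ for all $i$. Lagrange interpolation at $n_0,\dots,n_8$ gives $CP(\Z)\subseteq\Z$, where
$$C=(8m^4)!\,\big((18m^2)!\big)^8.$$
Thus the values of $u/u(0)$ are $C$-th roots of unity. Since $\partial^9u=1$, the sequence $u/u(0)$ is determined by its values at $1,\dots,8$. Finally, $u(0)$ is determined by $u/u(0)$ and $\eta$, because $u(0)\Av(u/u(0))=\eta/m\neq0$. This leaves an explicit finite list of candidates with cyclotomic values, and each can be tested.

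(2) Let $\omega(n)=\ee(n(n-m)/(2m^2))$. For integers $i,t$ we have
$$\omega(i+mt)=\omega(i)\,\ee(it/m).$$
So $\omega^{\pm1}$ equals $1$ on $m\Z$, and has average zero on every other residue class modulo $m$. It follows that $\Av((\omega z)^{\pm1})=z(0)^{\pm1}/m$. Hence $\omega z\in\Rcal_m$. Taking $z=1$ shows that $\omega\in\Rcal_m$, and $z=(\omega z)/\omega$.
\end{proof}

\subsection{Evaluation of polynomials}
\begin{proposition}\label{eval}
The set $\{(\nu,c,F_\nu(c)):\nu\in\N,\ c\in\CC^k\}$ is admissible.
\end{proposition}

\begin{proof}
Call $a\in\CC^k$ \emph{good} if none of its coordinates is zero or a root of unity.

\emph{Step 1: configurations.}
Let $F\in\N[T_1,\dots,T_k]$ be nonzero. Compute $D_s$ and $P_s$ as in Proposition \ref{corr}, and let $m$ be a common denominator of the coefficients of the $P_s$. A \emph{configuration} is a tuple $\zz=(z_s,z_s')_{1\leq s\leq r}$ of quotients of two members of $\Rcal_m$, such that $\Av(z_s)=\Av(z_s')$ for $s>k$. By Lemma \ref{rigid}(1), there are finitely many configurations and we can list them. For $a\in(\CC^\times)^k$, call $v$ a \emph{value of $\zz$ at $a$} if there are periodic sequences $w_1,\dots,w_r$ with
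\begin{equation}\label{machine}
\begin{aligned}
w_s(n)&=a_sw_s(n-1)+z_s(n)-a_s^{D_s}z_s'(n)&&(s\leq k),\\
w_s(n)&=w_s(n-1)+z_s(n)-z_s'(n),\quad\Av(w_s)=D_s\Av(z_s)&&(s>k),\\
v&=\Av(w_1\cdots w_r).
\end{aligned}
\end{equation}

By Lemma \ref{rigid}(2), the phases $z_s(n)=\ee(P_s(n))$ and $z_s'(n)=z_s(n-D_s)$ form a configuration. We call it \emph{standard}. For it, the sequences
$$w_s(n)=\sum_{j=0}^{D_s-1}a_s^jz_s(n-j),\qquad\text{with }a_s=1\text{ for }s>k,$$
satisfy the first two lines of \eqref{machine}. By Proposition \ref{corr}, $F(a)$ is therefore a value of the standard configuration at every $a\in(\CC^\times)^k$.

\emph{Step 2: a test point.}
Let $\zz$ be any configuration, and let $\Pi$ be a common period of its members. For $s>k$, the second line of \eqref{machine} has exactly one periodic solution, and it does not depend on $a$. Let $a$ be good and $s\leq k$. Two solutions of the first line differ by a multiple of $a_s^n$, so the only periodic one is
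$$w_s(n)=\frac1{1-a_s^\Pi}\sum_{j=0}^{\Pi-1}a_s^j\big(z_s(n-j)-a_s^{D_s}z_s'(n-j)\big).$$
Thus $\zz$ has exactly one value $\Psi_\zz(a)$ at each good point. Here $\Psi_\zz$ is a computable rational function with cyclotomic coefficients, regular at all good points.

The set $\Z_{\geq2}^k$ is Zariski dense and consists of good points. A search therefore finds $b\in\Z_{\geq2}^k$ such that $\Psi_\zz(b)\neq F(b)$ for each of the finitely many $\zz$ with $\Psi_\zz\neq F$. For good $a$ and any $v\in\CC$, we conclude that
\begin{equation}\label{test}
v=F(a)\iff\text{some configuration has value $F(b)$ at $b$ and value $v$ at $a$.}
\end{equation}
Indeed, the standard configuration gives the forward implication. Conversely, the value $F(b)$ at $b$ forces $\Psi_\zz=F$.

\emph{Step 3: one tower for all $F$.}
Let $\Vcal^+$ be the set of triples $(\nu,a,v)$ such that $F=F_\nu$ is nonzero with nonnegative coefficients, $a_s^{D_s}\notin\{0,1\}$ for $s\leq k$, and the right side of \eqref{test} holds. This set is admissible, for the following reasons.
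\begin{itemize}
\item The tuples $(\nu,m,D_1,\dots,D_r,b,F_\nu(b))$ produced above form a recursively enumerable set. By Proposition \ref{basic}(2), we may use them as constants.
\item The powers $a_s^{D_s}$ and $b_s^{D_s}$ are available as constants by Proposition \ref{basic}(3).
\item A configuration is described by $4r$ unknown phases in $\Rcal_m$ and finitely many conditions on averages.
\item The two copies of \eqref{machine}, at $a$ and at $b$, consist of tower recurrences and conditions on averages.
\end{itemize}
As $r$ depends only on $k$, this is a single tower.

Every $F_\nu$ is, computably, a difference of two nonzero polynomials with nonnegative coefficients. Two copies of $\Vcal^+$ therefore give an admissible set $\Vcal\subseteq\N\times(\CC^\times)^k\times\CC$ such that, for all $\nu$ and all good $a$,
$$(\nu,a,v)\in\Vcal\iff v=F_\nu(a).$$

\emph{Step 4: arbitrary points.}
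Let $\mathbf1=(1,\dots,1)$. For $t\in\N$, let $\nu[t]$ be the least index of the polynomial $F_\nu(T-t\mathbf1)$; it is computable from $(\nu,t)$. We claim that $v=F_\nu(c)$ if and only if there is $t\in\N$ with
$$\big(\nu[t+3i],\ c+(t+3i)\mathbf1,\ v\big)\in\Vcal\qquad\text{for }i=0,\dots,k.$$
If $v=F_\nu(c)$, take $t$ so large that all $k+1$ points are good. Conversely, suppose the condition holds. The points then have nonzero coordinates. For each $s$, the number $c_s+t+3i$ lies on the unit circle for at most one $i$. Hence one of the $k+1$ points is good, and $v=F_\nu(c)$. This proves the claim, and with it the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (a), and write $E$ as in \eqref{normal}. The set $R$ is admissible by Proposition \ref{basic}(2), and the values $F_{\nu_i}(c)$ are available as constants by Proposition \ref{eval}. So $E$ is admissible. Proposition \ref{affine} now gives (c), together with the bound on degree growth.

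Assume (c). Then (b) holds for $V=\A^k\times\A^d$, the first projection $\pi$, and the monoid generated by the automorphism $(c,x)\mapsto(c,f_c(x))$.

Assume (b), and fix finitely many generators of $M$. We have $|M\cdot x|\leq N$ if and only if the words of length $\leq N$ send $x$ to at most $N$ points. This condition defines a constructible subset of $V$ over $\Q$. By quantifier elimination, its image under $\pi$ is constructible and computable from $N$. Taking the union over $N$ gives (a).

For the remaining assertions, let $E_e\subseteq\CC^k$ be the set listed by the $e$-th program. The set $\bigcup_eE_e\times\{e\}\subseteq\CC^{k+1}$ is listable, so it has the form (c) for some quadratic automorphism $\tilde f$. Adding $e$ to the $(k+1)$-st coordinate of $\tilde f$ gives the required automorphism for $E_e$.
\end{proof}

\section{Dynamical corollaries}\label{sect:4}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
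A constructible subset of $\CC^k$ contained in $\bar\Q^k$ is countable, hence finite. The finite constructible sets defined over $\Q$ are the finite unions of Galois orbits of algebraic points, and one passes effectively between the two descriptions. So a subset of $\bar\Q^k$ is listable if and only if it is Galois-stable and recursively enumerable. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dec}]
Apply Theorem \ref{main} with $k=1$, and replace each resulting $f$ by its product with the identity of $\A^1$. The dimension is still fixed, and the set of periodic points of each $f_c$ is now empty or infinite.

Given a program, let $E=\CC$ if it halts and $E=\varnothing$ otherwise. This set is listable, uniformly in the program. We obtain (2), and also the $\Sigma^0_1$-hardness in (1). If countably many constructible sets cover $\CC$, then one of them is cofinite, so finitely many of them cover $\CC$. Applied to the sets $\{c:f_c^N\text{ has a fixed point}\}$, this shows that the property over $\CC$ is $\Sigma^0_1$.

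The property over $\bar\Q$ says that for every algebraic $c$ there is $N$ such that $f_c^N$ has a fixed point, so it is $\Pi^0_2$. Given a program, let $E$ be the set of algebraic numbers whose degree is an input on which the program halts. This set is listable, uniformly in the program. It contains $\bar\Q$ if and only if the program halts on all positive integers, which is a $\Pi^0_2$-complete condition.
\end{proof}

The theorem also has a representation-theoretic form. For an automorphism $g$ of $\CC^d$, let $A(g)=\CC[x_1,\dots,x_d]\rtimes_g\Z$ be the associated skew Laurent polynomial ring. It is a Noetherian domain.

\begin{corollary}
For every listable $E\subseteq\CC^k$ there is a quadratic automorphism $f$ such that $A(f_c)$ has a nonzero finite-dimensional module if and only if $c\in E$.
\end{corollary}

\begin{proof}
The support in $\CC^d$ of a nonzero finite-dimensional $A(g)$-module is a nonempty finite set permuted by $g$. Conversely, the functions on a finite orbit of $g$ form such a module. So $A(g)$ has one exactly when $g$ has a periodic point, and Theorem \ref{main} applies.
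\end{proof}

\begin{thebibliography}{99}

\bibitem{bcw}
Bass, H., Connell, E., Wright, D.
\emph{The Jacobian conjecture: reduction of degree and formal expansion of the inverse.}
Bull. Amer. Math. Soc. (N.S.) 7 (1982), 287--330.

\bibitem{bell}
Bell, J.
\emph{An undecidable problem in dynamics.}
arXiv:2610.22123

\bibitem{bss}
Blum, L., Shub, M., Smale, S.
\emph{On a theory of computation and complexity over the real numbers: NP-completeness, recursive functions and universal machines.}
Bull. Amer. Math. Soc. (N.S.) 21 (1989), 1--46.

\bibitem{davis}
Davis, M.
\emph{Hilbert's tenth problem is unsolvable.}
Amer. Math. Monthly 80 (1973), 233--269.

\bibitem{demeyer}
Demeyer, J.
\emph{Diophantine sets over polynomial rings and Hilbert's tenth problem for function fields.}
Ph.D. thesis, Ghent University, 2007.

\bibitem{denef}
Denef, J.
\emph{Diophantine sets over $\Z[T]$.}
Proc. Amer. Math. Soc. 69 (1978), 148--150.

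\bibitem{ee}
Eisenbud, D., Evans, E. G.
\emph{Every algebraic set in $n$-space is the intersection of $n$ hypersurfaces.}
Invent. Math. 19 (1973), 107--112.

\bibitem{gwon}
Gwon, G.
\emph{Undecidability of finite orbit recognition in polynomial maps.}
arXiv:2510.00412

\bibitem{kim}
Kim, Y. K.
\emph{Upper bounds on the sizes of finite orbits for unramified morphisms.}
arXiv:2508.12639

\bibitem{lt}
Lisovyy, O., Tykhyy, Y.
\emph{Algebraic solutions of the sixth Painlev\'e equation.}
J. Geom. Phys. 85 (2014), 124--163.

\bibitem{ms}
Matsuzawa, Y., Sano, K.
\emph{On the height boundedness of periodic and preperiodic points of dominant rational self-maps on projective varieties.}
arXiv:2603.09010

\bibitem{psw}
Pogudin, G., Scanlon, T., Wibmer, M.
\emph{Solving difference equations in sequences: universality and undecidability.}
arXiv:1909.03239

\bibitem{poonen}
Poonen, B.
\emph{Automorphisms mapping a point into a subvariety.}
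arXiv:0902.3571

\bibitem{skandalis}
Skandalis, K.
\emph{On the characterization of recursively enumerable sets as pseudo-Diophantine.}
Proc. Amer. Math. Soc. 123 (1995), 555--558.

\bibitem{whang1}
Whang, J. P.
\emph{On periodic orbits of polynomial maps.}
arXiv:2305.13529

\bibitem{whang2}
Whang, J. P.
\emph{On finite categories of algebraic varieties.}
arXiv:2309.04080

\end{thebibliography}
\end{document}
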